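\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title[Isoperimetry in AH manifolds of any dimension]{Uniqueness of large isoperimetric regions in asymptotically hyperbolic manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

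\begin{document}

\begin{abstract}
We prove that an asymptotically hyperbolic manifold of dimension $n\geq 3$, with scalar curvature at least $-n(n-1)$ and timelike mass vector, has exactly one isoperimetric region of each large volume. The boundaries of these regions foliate the end. This was known only in dimension three, and only for metrics asymptotic to Schwarzschild-anti-deSitter.

Along the way, we show that the renormalized volume is non-negative in every dimension. This too was known only for $n=3$.
\end{abstract}
\maketitle

\section{Introduction}

An asymptotically hyperbolic manifold models a slice of an isolated gravitating system that reaches out to null infinity. One expects the mass to single out a center, and the large solutions of the isoperimetric problem to be nearly round balls about that center. The difficulty is that the mass changes the area of a large sphere by an amount that tends to zero, while the compact part of the manifold can change it by an amount of order one.

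O.\ Chodosh \cite{Ch} confirmed this expectation for three-manifolds with $R_g\geq-6$ that agree with Schwarzschild-anti-deSitter outside a compact set. O.\ Chodosh, M.\ Eichmair, Y.\ Shi and J.\ Zhu \cite{CESZ} extended his theorem to three-manifolds that differ from Schwarzschild-anti-deSitter by $O(e^{-5r})$. As far as we know, theirs is the strongest result to date. Our main result removes both the restriction on the dimension and the rotational symmetry of the leading term of the metric (see \S\ref{sec:defi} for the definitions).

\begin{theo}\label{theo:main}
Let $(M,g)$ be an asymptotically hyperbolic manifold of dimension $n\geq3$ with future timelike mass vector. Suppose that $R_g\geq-n(n-1)$ and that $\partial M$, if non-empty, has mean curvature at most $n-1$. Then for every sufficiently large $V$ there is exactly one isoperimetric region of volume $V$. It is bounded by $\partial M$ and a smooth sphere of constant mean curvature, and these spheres foliate the complement of a compact set.
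\end{theo}

The mass aspect function may change sign, or fail to exist. The topology of $M$ is arbitrary, and $\partial M$ need not be connected or outermost. The bound on $R_g$ cannot be dropped, by \cite[\S10]{Ch}. When $\partial M=\emptyset$, the positive mass theorem says that the hypothesis on the mass vector excludes only hyperbolic space. See \cite{Wa,CH} for spin manifolds, and \cite{HKLZ}, where more derivatives of the metric are controlled, for the general case.

\subsection{The renormalized volume}
The proof also determines the isoperimetric profile $A_g$. Let $A_b$ be the profile of hyperbolic space and $R$ the radius of the hyperbolic ball of volume $V$. Then
\begin{equation}\label{eq:profile}
A_g(V)=A_b\big(V-V(M,g)\big)+(\mu+o(1))\,e^{-R}\qquad\text{as }V\to\infty .
\end{equation}
Here $V(M,g)$ is the renormalized volume and $\mu$ is a dimensional multiple of the mass. For $n=3$ this is the expansion in \cite[\S1.1]{Ch}. To keep large regions from drifting away, one needs to know the sign of $V(M,g)$.

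\begin{theo}\label{theo:vol}
Let $(M,g)$ be asymptotic to hyperbolic space, of dimension $n\geq3$. Suppose that $R_g\geq-n(n-1)$ and that $\partial M$, if non-empty, has mean curvature at most $n-1$. Then
\[
V(M,g)+\frac{1}{n-1}\,|\partial M|_g\geq0 .
\]
The inequality is strict under the hypotheses of Theorem \ref{theo:main}.
\end{theo}

For $n=3$, inequalities of this kind are due to S.\ Brendle and O.\ Chodosh \cite{BC}, \cite[\S5]{Ch}. They were extended in \cite{DKM,KOP}, and to arbitrary topology (without boundary) by S.\ McCormick \cite{Mc}. For $n\geq4$ there are perturbative results, such as \cite{HJS,DKM}, and the general case is left open in \cite{Mc}. The papers \cite{DKM,KOP,Mc} also treat slower decay, which we do not consider.

\subsection{Related works}

\subsubsection{CMC hypersurfaces}
In dimension three, foliations of the end by spheres of constant mean curvature (CMC) were constructed by R.\ Rigger \cite{Ri}, by A.\ Neves and G.\ Tian \cite{NT}, and, for a timelike mass vector, by C.\ Nerz \cite{Ne}. Their uniqueness statements concern surfaces that are already known to be reasonably well centered. We construct the foliation in all dimensions by a Lyapunov--Schmidt reduction, in the manner of \cite{Ye,BE}.

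\subsubsection{Isoperimetric regions}
H.\ Bray \cite{Br} solved the isoperimetric problem in Schwarzschild, and his method was adapted to Schwarzschild-anti-deSitter in \cite{CGGK}. Large regions in asymptotically flat manifolds are characterized in \cite{EM,CESY}. The asymptotically hyperbolic results of \cite{Ch,JSZ,CESZ} rest on inverse mean curvature flow and the Hawking mass, and we use neither.

\subsection{Outline of the proof of Theorems \ref{theo:main} and \ref{theo:vol}}
We first show that the isoperimetric deficit of a set in $\HH^n$ controls, in $L^2$, the angle between its normal and the radial direction from some point. Estimates of this type are due to N.\ Fusco and V.\ Julin \cite{FJ} in $\RR^n$, and to V.\ B\"ogelein, F.\ Duzaar and C.\ Scheven \cite{BDS} for sets of bounded volume in $\HH^n$. We need a constant that does not depend on the volume. It follows that a local limit of large isoperimetric regions is bounded, has bounded complement, or resembles a horoball.

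To such limits we assign a renormalized version $J$ of the brane action used by L.\ Andersson, M.\ Cai and G.\ Galloway \cite{ACG}. Comparison with centered balls gives $J\leq0$. On the other hand, we show that $J>0$ on every region other than $M$. This is the only step that uses the curvature inequalities, and the empty region gives Theorem \ref{theo:vol}. The proof uses M.\ Gromov's $\mu$-bubbles \cite{Gr}, with a prescribed mean curvature that exceeds $n-1$ by a function of small integral. A region of negative action would produce a bubble that violates the positive mass theorem in dimension $n-1$, as in the argument of R.\ Schoen and S.-T.\ Yau \cite{Sc}. For strictness we force minimizers through a chosen small ball, an idea we take from \cite{Liu,CCE}.

Hence large isoperimetric regions exhaust $M$. The mass then penalizes off-center regions, and the remaining analysis is local.

For $n\geq8$ the bubble may be singular. In that case, and only then, we rely on the recent preprint of S.\ Brendle and Y.\ Wang \cite{BW}, stated here as Theorem \ref{theo:BW}.

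\subsection{Structure of the paper}
Notation is fixed in \S\ref{sec:defi}, and \S\ref{sec:fund} treats almost minimizing regions. The quantitative isoperimetric inequality is proven in \S\ref{sec:quant} and the effect of the mass is estimated in \S\ref{sec:mass}. We prove Theorem \ref{theo:vol} in \S\ref{sec:vol}, locate large isoperimetric regions in \S\ref{sec:large}, and prove Theorem \ref{theo:main} in \S\ref{sec:proof}. Appendix \ref{app:cmc} constructs the CMC foliation. Appendix \ref{app:bubble} contains the stability argument for the bubble.

\section{Definitions and notation}\label{sec:defi}

Throughout, $n\geq3$ and $m=n-1$. We fix an origin $o$ in hyperbolic space $(\HH^n,b)$ and polar coordinates $(r,\theta)$ about it, and we write $|\xi|=d(o,\xi)$. Geometric quantities without a subscript refer to $b$.

\subsection{Asymptotically hyperbolic metrics}
\begin{defi}\label{defi:AH}
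Let $(M,g)$ be a smooth, connected, complete $n$-manifold with compact, possibly empty, boundary. It is \emph{asymptotic to hyperbolic space} if the complement of a compact set is identified with the exterior of a ball in $\HH^n$ so that, for some $\tau>n-1$, the tensor $h=g-b$ satisfies
\[
|h|+|\nabla h|+|\nabla^2h|=O(e^{-\tau r}).
\]
It is \emph{asymptotically hyperbolic} if in addition $2\tau>n+2$ and, for some $\tau'>n$,
\begin{enumerate}
\item $R_g+n(n-1)=O(e^{-\tau'r})$, and
\item $h=h_1+h_2$ with smooth tensors such that $\nabla^kh_1=O(e^{-\tau r})$ for $k\leq3$ and $\nabla^kh_2=O(e^{-\tau'r})$ for $k\leq2$.
\end{enumerate}
\end{defi}

The condition $2\tau>n+2$ is automatic if $n\geq4$. The metrics in the uniqueness theorems of \cite{Ch,CESZ} satisfy this definition. We decrease the exponents so that $\tau<n$ and $\tau'\leq2\tau$. The mean curvature of $\partial M$ is computed with the normal pointing into $M$, with the sign for which the horizon of Schwarzschild-anti-deSitter in \cite{Ch} has $H=2$.

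Fix a large $r_0$. For $\rho\geq r_0$, $B_\rho$ denotes both the centered ball in $\HH^n$ and the compact part of $M$ cut off by $\{r=\rho\}$. We write $B_s(y)$ for other hyperbolic balls. Let $\chi_0$ be a cutoff function on $M$ that is $0$ on $B_{r_0}$ and $1$ outside $B_{r_0+1}$. The \emph{renormalized volume} is
\[
V(M,g)=\lim_{\rho\to\infty}\big(|B_\rho|_g-|B_\rho|_b\big).
\]

For a function $W$ put $\UU(W)=W(\Div h-d\tr h)+(\tr h)\,dW-h(\nabla W,\cdot)$. If $\nabla^2W=Wb$, then
\begin{equation}\label{eq:divU}
\Div\UU(W)=W\cL h,\qquad \cL h=\Div\Div h-\Delta\tr h+m\tr h .
\end{equation}
Here $\cL$ is the linearized scalar curvature, so $\cL h=O(e^{-\tau'r})$ in the asymptotically hyperbolic case. The mass functional $\MM(W)=\lim_{\rho\to\infty}\int_{\partial B_\rho}\UU(W)(\partial_r)$ of \cite{CH} is then defined. The mass vector is \emph{future timelike} if $\MM(\cosh r)$ exceeds the length of the vector with entries $\MM(\theta_i\sinh r)$. In that case we compose the chart with an isometry of $\HH^n$ to arrange that
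\begin{equation}\label{eq:mass}
\MM(W)=\mu\,W(o),\qquad \mu>0 .
\end{equation}

\subsection{Isoperimetric regions}
A \emph{region} is a set $\Omega\subset M$ whose complement $N=M\setminus\Omega$ has locally finite perimeter in an extension of $M$ across $\partial M$. Null sets are ignored. We write $\Sigma$ for the boundary of $N$, $\nu$ for the unit normal pointing into $N$, and $P_g(\Omega)$ for the perimeter. Thus the part of $\partial M$ that $\Omega$ fails to enclose counts as perimeter, as in \cite{Ch}. Set
\[
A_g(V)=\inf\{P_g(\Omega):|\Omega|_g=V\}.
\]
A region attaining the infimum is \emph{isoperimetric}. Recall that $A_b'(V)=m\coth R$ when $V=|B_R|_b$. The \emph{deficits} are
\[
D_b(\Omega)=P_b(\Omega)-A_b(|\Omega|_b),\qquad D_g(\Omega)=P_g(\Omega)-A_b\big(|\Omega|_g-V(M,g)\big).
\]
A region containing $B_{r_0}$ may be regarded as a subset of $\HH^n$. For such a region put
\[
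\cE(\Omega)=\int_\Sigma(dA_g-dA_b)+m\int_N(dV_g-dV_b).
\]
If it has large finite volume $|\Omega|_g=|B_R|_b$, then
\begin{equation}\label{eq:DgDb}
D_g(\Omega)=D_b(\Omega)+\cE(\Omega)+O(e^{-2R}),
\end{equation}
because $|\Omega|_g-V(M,g)=|\Omega|_b-\int_N(dV_g-dV_b)$.

\subsection{Radial fields and tilt}
For $\xi\in\HH^n$ let $\beta=d(\xi,\cdot)-|\xi|$. For an ideal point $\xi$, let $\beta$ be the limiting Busemann function. In both cases $\beta\leq r$, and $X=\nabla\beta$ is a unit field with $\Div X\geq m$, with equality if $\xi$ is ideal. Put
\[
\nu^\top=\nu-\ip{\nu}{X}X,\qquad T(\Omega)=\int_\Sigma\big(1-\ip{\nu}{X}\big)\,dA .
\]
We call $T$ the \emph{tilt}.

If $\xi$ is ideal, we use upper half-space coordinates $(x,t)$ with $\xi=\infty$, $o=(0,1)$ and $t=e^{-\beta}$. If $\xi\in\HH^n$, we put $t=e^{-d(\xi,\cdot)}$ and let $x\in\SS^m$ be the direction from $\xi$. Suppose that $\Omega=\{t>u(x)\}$, that $\ip\nu X\geq\frac12$, and that $\Sigma$ has distance at least $1$ from $\xi$. Then
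\begin{equation}\label{eq:graph}
|\nabla u|\leq C,\qquad C^{-1}T(\Omega)\leq\int u^{-m}|\nabla u|^2\,dx\leq C\,T(\Omega),
\end{equation}
and the same holds over any subset of the $x$-domain. For ideal $\xi$ the exact tilt is $\int u^{-m}(\sqrt{1+|\nabla u|^2}-1)\,dx$, so the first bound on $T$ holds for all graphs. The integrand in \eqref{eq:graph} is a multiple of $|\nabla w|^2$, where
\begin{equation}\label{eq:w}
w=u^{1-m/2}\ \text{ if } m\geq3,\qquad w=-\log u\ \text{ if } m=2 .
\end{equation}

\section{Fundamental properties of almost minimizing regions}\label{sec:fund}

In this section $(M,g)$ is only assumed to be asymptotic to hyperbolic space. A region $\Omega$ is a \emph{$\Lambda$-minimizer} if
\[
P_g(\Omega;U)\leq P_g(\tilde\Omega;U)+\Lambda|\tilde\Omega\triangle\Omega|_g
\]
whenever $\tilde\Omega\triangle\Omega\Subset U$ and $U$ is a ball of radius $3$. It is \emph{$\epsilon$-outer-minimizing} if no bounded enlargement lowers its perimeter by more than $\epsilon$. We omit $\epsilon$ when it is zero.

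We use the following standard facts \cite{Ta,Ma,Mo}. The perimeter of a $\Lambda$-minimizer in unit balls is uniformly bounded, so
\begin{equation}\label{eq:tail}
\int_{\Sigma\setminus B_\rho}e^{-\tau r}dA+\int_{M\setminus B_\rho}e^{-\tau r}dV\leq Ce^{(m-\tau)\rho}.
\end{equation}
Uniform lower density bounds hold for $N$ everywhere, and for $\Omega$ away from $\partial M$. In particular, a $\Lambda$-minimizer of finite volume is bounded. A sequence of $\Lambda$-minimizers has a subsequence converging in $L^1_{loc}$ to a $\Lambda$-minimizer. Away from $\partial M$, the boundaries and the perimeter measures converge, and the convergence is $C^1$ near smooth points of the limit.

\begin{lemm}\label{lemm:profile}
There are $V_1,\Lambda$ so that $A_g$ is non-decreasing and Lipschitz on $[V_1,\infty)$, and the following holds for all large $V$. Isoperimetric regions of volume $V$ are $\Lambda$-minimizers. Moreover, there are $\Lambda$-minimizers $\Omega_j$ with $|\Omega_j|_g\to V$ and $P_g(\Omega_j)\to A_g(V)$.
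\end{lemm}
\begin{proof}
Large coordinate spheres are mean convex, so intersecting with a large $B_\rho$ does not increase perimeter. This gives monotonicity. Under the flow of $\chi_0\partial_r$, the logarithm of the volume of a large region grows at rate at least $\frac12$, and the logarithm of its perimeter changes at a bounded rate. Since $A_g(V)\leq CV$, it follows that $A_g$ is Lipschitz for large $V$, say with constant $\Lambda_0$. Hence isoperimetric regions are $\Lambda_0$-minimizers.

On the complete metric space of sets with $V_1\leq|\Omega|_g<\infty$, with the $L^1$ distance, the functional $P_g(\Omega)+2\Lambda_0\big||\Omega|_g-V\big|$ is lower semicontinuous. It is at least $A_g(V)+\Lambda_0\big||\Omega|_g-V\big|$, and its infimum is $A_g(V)$. Ekeland's variational principle gives the $\Omega_j$, with $\Lambda=2\Lambda_0+1$.
\end{proof}

We call a $\Lambda$-minimizer of large volume $V$ \emph{almost isoperimetric} if $P_g(\Omega)\leq A_g(V)+V^{-1}$. It is then $V^{-1}$-outer-minimizing.

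\begin{lemm}\label{lemm:reg}
Given $\Lambda,\gamma>0$, there is $\epsilon>0$ with the following property, for every finite or ideal $\xi$. Let $\Omega$ be an $\epsilon$-outer-minimizing $\Lambda$-minimizer, and let $y\in\Sigma$ satisfy $r(y)\geq\epsilon^{-1}$ and $\int_{\Sigma\cap B_2(y)}|\nu^\top|^2\leq\epsilon$. Then $y\neq\xi$, $\Sigma$ is $C^1$ near $y$, and $\ip\nu X\geq1-\gamma$ at $y$.
\end{lemm}
\begin{proof}
Take counterexamples with $\epsilon\to0$, move the points $y$ to a fixed point by isometries, and pass to a limit of the sets and of the points $\xi$. We obtain an outer-minimizing $\Lambda$-minimizer in $B_2(y)\subset\HH^n$ with $\nu^\top=0$. Its indicator is a function of $\beta$, so its boundary is a union of level sets. These cannot include very small spheres about $\xi$, since filling or emptying the enclosed ball would contradict $\Lambda$-minimality. By the perimeter bound, the union is locally finite. Thus the limit is smooth, $y\neq\xi$, and the convergence is $C^1$ near $y$. The level sets have positive mean curvature in the direction $X$, so the outer-minimizing property forces $\nu=X$. This is a contradiction.
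\end{proof}

\begin{lemm}\label{lemm:shape}
Let $\Omega$ be an outer-minimizing $\Lambda$-minimizer. Suppose that, for some $\xi$, $|\nu^\top|^2$ is integrable over $\Sigma$ outside a compact set. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\Omega$ is bounded.
\item[(b)] $N$ is bounded.
\item[(c)] The point $\xi$ is ideal. For large $|x|$ we have $\Omega=\{t>u(x)\}$, where $u$ is a positive $C^1$ function with $\nabla u\to0$ at infinity and $\int u^{-m}|\nabla u|^2<\infty$. Over any bounded set of $x$, $\Omega$ contains the points with $t$ large and omits those with $t$ small.
\end{enumerate}
\end{lemm}
\begin{proof}
By Lemma \ref{lemm:reg}, $\Sigma$ is $C^1$ outside a compact set, and $\ip\nu X\to1$ at infinity. Suppose first that $\xi$ is ideal. Choose a box $\{|x|\leq L,\ t_0\leq t\leq t_1\}$ containing $B_{r_0}$, outside of which $\ip\nu X\geq\frac12$. A vertical segment that misses the box crosses $\Sigma$ at most once, with $\Omega$ lying above the crossing. Hence
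\[
\Omega\cap\{t<t_0\}=\{u_-(x)<t<t_0\},\qquad\Omega\cap\{t>t_1\}=\{t>u_+(x)\}
\]
for continuous functions $u_-:\RR^m\to[0,t_0]$ and $u_+:\RR^m\to[t_1,\infty]$. By \eqref{eq:graph}, $u_-$ is Lipschitz, and $u_+$ is Lipschitz or identically $\infty$.

We claim that $u_-$ is either identically zero or positive everywhere. Otherwise use polar coordinates, with radius $\ell$, about a zero of $u_-$, and define $w$ from $u_-$ by \eqref{eq:w}. By \eqref{eq:graph} and Fubini's theorem, some ray contains a point where $u_->0$ and has $\int(w')^2\ell^{m-1}d\ell<\infty$, the integral being taken over $\{u_->0\}$. By the Cauchy--Schwarz inequality, $w$ stays finite along this ray for $\ell>0$. Moreover, as $\ell\to0$, we get $w=o(\ell^{1-m/2})$ if $m\geq3$, and $w=o(|\log\ell|^{1/2})$ if $m=2$. Both contradict $u_-\leq C\ell$.

If $u_-\equiv0$, then $u_+=t_1$ for $|x|>L$, and (b) holds. If $u_+\equiv\infty$, then $u_-=t_0$ for $|x|>L$, and (a) holds. Otherwise (c) holds. When $\xi\in\HH^n$, the function $u_-$ is defined on $\SS^m$, and the same claim gives (a) or (b).
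\end{proof}

\section{A quantitative isoperimetric inequality in hyperbolic space}\label{sec:quant}

\begin{prop}\label{prop:quant}
There is a constant $C_n$, depending only on $n$, so that for every bounded set $\Omega\subset\HH^n$ of finite perimeter there is $\xi\in\HH^n$ with
\[
\int_\Sigma|\nu^\top|^2\,dA\leq C_nD_b(\Omega).
\]
\end{prop}

We cut $\Omega$ into pieces of equal volume and symmetrize each piece. Reductions by equal-volume cuts are familiar from \cite{FMP}. Here the gain comes from the improvement of the L\'evy--Gromov inequality under a diameter bound, which goes back to \cite{BBG}.

\begin{proof}
Let $e_0,\dots,e_n\in\RR^n=T_o\HH^n$ be the unit vectors to the vertices of a regular simplex centered at the origin. Let $C_j$ be the cone of vectors $y$ with $\ip y{e_j}=\max_i\ip y{e_i}$. Its link $\Gamma_j\subset\SS^m$ is convex, has volume $|\SS^m|/(n+1)$, and has diameter $D<\pi$.

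Let $I(a)$ be the perimeter of a cap filling the fraction $a$ of $\SS^m$, divided by $|\SS^m|$. We claim that there is $\kappa=\kappa(n)>1$ so that every $E\subset\Gamma_j$ with $|E|=a|\Gamma_j|$ satisfies
\begin{equation}\label{eq:LG}
P(E;\operatorname{int}\Gamma_j)\geq\kappa\,|\Gamma_j|\,I(a).
\end{equation}
By E.\ Milman's theorem \cite{Mi} (see \cite{CM} for non-smooth domains), the normalized isoperimetric profile of a convex domain of diameter $D$ in $\SS^m$ is at least the infimum of the profiles of the intervals $[s,s+D]\subset[0,\pi]$ with normalized density $\sin^{m-1}$. This density is log-concave, so subintervals containing an endpoint are optimal. The profile at $a$ is therefore at least the infimum of $\lambda^{-1}I(c+\lambda a)$. Here $\lambda\leq\lambda_0(n)<1$ is the fraction of the total weight carried by $[s,s+D]$, and $0\leq c\leq1-\lambda$. The function $I^{m/(m-1)}$ is concave and non-negative on $[0,1]$, so $I(c+\lambda a)\geq\lambda^{(m-1)/m}I(a)$. This proves \eqref{eq:LG} with $\kappa=\lambda_0^{-1/m}$.

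Let $V=|\Omega|>0$. Transport the cones from $o$ to $\xi$ along the geodesic and exponentiate, obtaining a partition of $\HH^n$ into cones $C_j(\xi)$. The vector $Z(\xi)=\sum_j|\Omega\cap C_j(\xi)|\,e_j$ depends continuously on $\xi$. If $\xi$ is far from $o$ in the direction $\theta$, all of $\Omega$ is seen from $\xi$ in directions close to $-\theta$. Only cones with $\ip{e_j}\theta<0$ then meet $\Omega$, so $\ip{Z(\xi)}\theta<0$. By Brouwer's theorem, $Z(\xi)=0$ for some $\xi$. For this $\xi$, each cone contains volume $V/(n+1)$ of $\Omega$.

Fix $j$, put $s=d(\xi,\cdot)$, and let $a(s)$ be the fraction of $C_j(\xi)\cap\partial B_s(\xi)$ that lies in $\Omega$. Let $\Omega^*$ be the union of coaxial caps filling the fraction $a(s)$ of $\partial B_s(\xi)$. Then $|\Omega^*|=V$, and $P(\Omega^*)$ is at most the total variation of the $\RR^2$-valued measure
\[
|\SS^m|\,\big(\sinh^{m-1}(s)\,I(a)\,ds,\ -\sinh^m(s)\,Da\big).
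\]
Push the measures $\kappa^{-1}|\nu^\top|\,dA$ and $\ip\nu X\,dA$ on $\Sigma\cap\operatorname{int}C_j(\xi)$ forward by $s$. By the co-area formula and \eqref{eq:LG}, the first image is at least $\frac1{n+1}$ times the first component above. Since $X$ is tangent to $\partial C_j(\xi)$, the divergence theorem shows that the second image is $\frac1{n+1}$ times the second component. Hence
\[
\int_{\Sigma\cap\operatorname{int}C_j(\xi)}\sqrt{\kappa^{-2}|\nu^\top|^2+\ip\nu X^2}\,dA\geq\frac{P(\Omega^*)}{n+1}\geq\frac{A_b(V)}{n+1}.
\]
The integrand is at most $1-\frac12(1-\kappa^{-2})|\nu^\top|^2$. Summing over $j$ finishes the proof.
\end{proof}

\section{Mass bounds for regions containing a large ball}\label{sec:mass}

In this section $(M,g)$ is asymptotically hyperbolic and satisfies \eqref{eq:mass}. Let $S_s=\{\beta=s\}$.

\begin{prop}\label{prop:mass}
For every $\lambda>0$ there are $c,s_0,\delta>0$ so that the following holds for every finite or ideal $\xi$. Let $\Omega\supset B_\delta$ have $C^1$ boundary with $\ip\nu X\geq\frac12$. If $\xi\in\HH^n$, assume also that $B_1(\xi)\subset\Omega$. Then
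\[
\cE(\Omega)\geq c\,\Theta-\lambda T(\Omega),\qquad\text{where}\quad\Theta=\int_{s_0}^\infty e^{-s}a(s)\,ds,\quad a(s)=\int_{N\cap S_s}e^{-mr}dA .
\]
Moreover, $\cE(B_\rho)=O(e^{-\rho})$ as $\rho\to\infty$.
\end{prop}
\begin{proof}
The set $N$ is invariant under the forward flow of $X$. We will use repeatedly that, for a positive weight $f$ with $|\nabla\log f|\leq C$, the integral of $f$ over a piece of $\Sigma$ is at most a constant times its integral over the part of $N$ swept out by that piece in unit time.

Put $k=\tr h-h(X,X)$ and $\zeta=m\tr h-\Div(kX)$. Then $\zeta=O(e^{-\tau r})$ outside $B_1(\xi)$, and $\tr_\Sigma h=k\ip\nu X+O(|h||\nu^\top|)$. Expanding the area and volume elements and applying the divergence theorem on $N$ gives
\begin{equation}\label{eq:expand}
2\cE(\Omega)=\int_N\zeta+O\Big(\int_\Sigma e^{-\tau r}|\nu^\top|+\int_Ne^{-2\tau r}\Big).
\end{equation}

\emph{Step 1: the integral of $\zeta$ over a level set.} Let $s$ be large. The ball or horoball $\{\beta\leq s\}$ contains $o$, so $\ip X{\partial_r}\geq\tanh(r/2)$ on $S_s$. Radial projection from $o$ therefore maps $S_s$ diffeomorphically to $\SS^m$, or to $\SS^m$ minus a point, and scales lengths by a factor comparable to $e^{-r}$. In particular $\int_{S_s}e^{-mr}$ is bounded above and below.

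Let $W=\cosh d(\xi,\cdot)/\cosh|\xi|$, or $W=e^\beta$ if $\xi$ is ideal. Then $\nabla^2W=Wb$, $W(o)=1$ and $0<W\leq e^r$. On $S_s$, $W$ is a constant $W_s\in[e^s/2,e^s]$. With $H=\Div X=m+O(e^{-2s})$, a direct computation on $S_s$ gives
\[
W_s^{-1}\,\UU(W)(X)=-Xk+H\,h(X,X)+\Big(\frac mH-\frac Hm\Big)k+\Div_{S_s}\big(h(X,\cdot)^\top\big).
\]
Up to the last term, this is $\zeta+O(e^{-2s}|h|)$. Integrate \eqref{eq:divU} over $\{\beta>s\}$. If $\xi$ is ideal, the flux through $\partial B_\rho\cap\{\beta\leq s\}$ is $O(e^se^{(m-\tau)\rho})$ and disappears in the limit. Since $\int_{\{r>s\}}e^r|\cL h|\to0$, we obtain from \eqref{eq:mass} that
\begin{equation}\label{eq:level}
\int_{S_s}\zeta=\frac{\mu+o(1)}{W_s}\qquad\text{as }s\to\infty,\text{ uniformly in }\xi .
\end{equation}
Together with \eqref{eq:expand} for $\xi=o$, this proves the last assertion.

\emph{Step 2: the part $\{\beta<s_0\}$.} The measure $e^{-mr}dA$ on the level sets is non-decreasing along the flow, because $\Div X\geq m\geq mX(r)$. Thus $a$ is non-decreasing, and $a(s_0+1)\leq e^{s_0+1}\Theta$. Also, the integral of $e^{(m-\tau)r}$ over the part of any geodesic outside $B_\delta$ is at most $Ce^{(m-\tau)\delta/2}$. Integrating along flow lines, we find
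\[
\int_{N\cap\{\beta<s_0+1\}}e^{-\tau r}\leq Ce^{(m-\tau)\delta/2}e^{s_0}\,\Theta .
\]
This bounds the contribution of $\{\beta<s_0\}$ to every term on the right of \eqref{eq:expand}.

\emph{Step 3: the part $\{\beta>s_0\}$.} Let $\bar a(s)$ be the fraction of $\SS^m$ covered by the projection of $N\cap S_s$. It is comparable to $a(s)$. The $L^1$ Poincar\'e inequality on $\SS^m$ and the bound $|\zeta|\leq Ce^{(m-\tau)s}e^{-mr}$ give, for almost every $s>s_0$,
\[
\Big|\int_{N\cap S_s}\zeta-\bar a(s)\int_{S_s}\zeta\Big|\leq Ce^{(m-\tau)s}\int_{\Sigma\cap S_s}e^{(1-m)r}.
\]
We integrate in $s$, using \eqref{eq:level} and the co-area formula. For $s_0$ large,
\[
\int_{N\cap\{\beta>s_0\}}\zeta\geq c_1\Theta-C\int_{\Sigma\cap\{\beta>s_0\}}e^{(m-\tau)\beta}e^{(1-m)r}|\nu^\top|,
\]
where $c_1>0$ does not depend on $s_0$. The last integral also dominates the surface term in \eqref{eq:expand} over $\{\beta>s_0\}$. As $\beta\leq r$ and $m\geq2$, the square of its weight is at most $e^{(n+2-2\tau)\beta}\cdot e^{-\beta}e^{-mr}$. By the Cauchy--Schwarz inequality, this integral is at most $C\big(e^{(n+2-2\tau)s_0}\,\Theta\,T\big)^{1/2}$. Finally, $\int_{N\cap\{\beta>s_0\}}e^{-2\tau r}\leq e^{(n-2\tau)s_0}\Theta$.

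Since $2\tau>n+2$, the claim follows by choosing first $s_0$ and then $\delta$ large.
\end{proof}

\section{The renormalized volume}\label{sec:vol}

In this section $(M,g)$ satisfies the hypotheses of the first assertion of Theorem \ref{theo:vol}. Fix an ideal point $\xi$ and put $Y=\chi_0X/|X|_g$. For any region, bounded or not, define the \emph{renormalized brane action}
\[
J(\Omega)=\int_\Sigma\big(1-g(\nu_g,Y)\big)\,dA_g+\int_N\big(m-\Div_gY\big)\,dV_g .
\]
The first integrand is non-negative. The second is $O(e^{-\tau r})$, and hence integrable over $M$. So $J$ is bounded below and lower semicontinuous in $L^1_{loc}$, and its sublevel sets have locally bounded perimeter. Thus $J$ attains its minimum. Note that $J(M)=0$.

By the divergence theorem, the contribution of $B_\rho$ to $J(\Omega)$ equals $P_g(\Omega;B_\rho)+m|N\cap B_\rho|_g$ minus the flux of $Y$ through $N\cap\partial B_\rho$. This has three consequences. First, bounded perturbations change $J$ as they change $P_g-m|\cdot|_g$. So minimizers are outer-minimizing $\Lambda$-minimizers, and Lemma \ref{lemm:shape} applies to them by \eqref{eq:tail}. Second,
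\begin{equation}\label{eq:Nbdd}
J(\Omega)=P_g(\Omega)+m|N|_g\qquad\text{if }N\text{ is bounded}.
\end{equation}
Third, suppose that $\Omega'=\HH^n\setminus N'$ has finite tilt and agrees with $\Omega$ outside a bounded set. The fluxes for $g$ and $b$ differ by $O(e^{(m-\tau)\rho})$, so
\begin{equation}\label{eq:JT}
J(\Omega)-T(\Omega')=\lim_{\rho\to\infty}\Big(P_g(\Omega;B_\rho)+m|N\cap B_\rho|_g-P_b(\Omega';B_\rho)-m|N'\cap B_\rho|_b\Big).
\end{equation}
In particular, $J(\emptyset)=|\partial M|_g+mV(M,g)$. Theorem \ref{theo:vol} is therefore a special case of the following result.

\begin{prop}\label{prop:J}
We have $J\geq0$. Under the hypotheses of Theorem \ref{theo:main}, $J(\Omega)>0$ for every region $\Omega\neq M$.
\end{prop}

We prove this by perturbing $J$. For large $\rho$ let $g_\rho$ equal $g$ on $B_\rho$ and $b+\chi(r-\rho)h$ outside, where $\chi$ is a fixed cutoff with $\chi=1$ near $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Then $R_{g_\rho}\geq-nm$, except on $B_{\rho+1}\setminus B_\rho$, where $R_{g_\rho}\geq-nm-Ce^{-\tau\rho}$. Put
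\[
\eta=C_1(\cosh\rho+\chi_0\cosh r)^{-\tau}.
\]
We have $|\nabla\eta|_{g_\rho}\leq(\tau+o(1))\eta$ as $\rho\to\infty$, and $m<\tau<n$. Hence we can fix $C_1,c_0>0$ so that for all large $\rho$,
\begin{equation}\label{eq:eta}
R_{g_\rho}+\frac nm(m+\eta)^2-2|\nabla\eta|_{g_\rho}\geq4c_0\eta,\qquad\int_M\eta\leq Ce^{(m-\tau)\rho}.
\end{equation}
Let $\varphi:M\to[0,1]$ be smooth, with compact support in $B_\rho\setminus B_{r_0}$. Let $J_\rho$ be the action of $g_\rho$, and set
\[
F(\Omega)=J_\rho(\Omega)+\int_N(\eta-\varphi)\,dV_{g_\rho}.
\]
Like $J$, this functional attains its minimum among all regions.

\begin{prop}\label{prop:bubble}
If $\Omega$ minimizes $F$ and $F(\Omega)<0$, then $\Sigma$ meets the support of $\varphi$.
\end{prop}

The proof is in Appendix \ref{app:bubble}.

\begin{proof}[Proof of Proposition \ref{prop:J}]
Suppose that $J$ has a minimizer $\Omega_0\neq M$. We must show that $J(\Omega_0)=0$, and that under the hypotheses of Theorem \ref{theo:main} no such minimizer exists. By \eqref{eq:tail} and \eqref{eq:eta},
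\begin{equation}\label{eq:Flim}
F(\Omega_0)\to J(\Omega_0)-\int_{N_0}\varphi\,dV_g\qquad\text{as }\rho\to\infty .
\end{equation}
If $J(\Omega_0)<0$, then taking $\varphi=0$ contradicts Proposition \ref{prop:bubble}. Thus $\min J=0$.

By \eqref{eq:Nbdd}, $\Omega_0$ is of type (a) or (c) in Lemma \ref{lemm:shape}. So $N_0$ contains $\overline{B_1(y)}$ for $y=(0,t)$ and all small $t$. Fix such a $y$, and take non-zero functions $\varphi_i$ supported in $B_1(y)$ with $\sup\varphi_i\to0$. By \eqref{eq:Flim} there are $\rho_i\to\infty$ so that the corresponding functionals have negative minima. By Proposition \ref{prop:bubble}, the boundaries of their minimizers meet $B_1(y)$. These regions are $\Lambda$-minimizers on any given compact set for large $i$, with uniform $\Lambda$. By lower semicontinuity, a subsequential limit has $J\leq0$. We have found a minimizer of $J$ whose boundary meets $\overline{B_1(y)}$.

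Now let $y_j=(0,t_j)$ with $t_j\to0$, and let $\Omega_j$ be the resulting minimizers. A subsequence converges to a minimizer $\Omega_\infty$. The second integrals in $J(\Omega_j)=0$ converge by dominated convergence, so the first integrals converge as well. By lower semicontinuity on $B_\rho$, the first integrals over $\Sigma_j\setminus B_\rho$ are then uniformly small for large $\rho$ and $j$. We may therefore use a single box in the proof of Lemma \ref{lemm:shape}, and the functions $u_{-}$ of the $\Omega_j$ are uniformly Lipschitz. Since $\Sigma_j$ meets $\overline{B_1(y_j)}$, the function $u_-$ of $\Omega_\infty$ vanishes at $x=0$. By that proof, $N_\infty$ is bounded, and \eqref{eq:Nbdd} gives $\Omega_\infty=M$.

It follows from the density bound that $\Omega_j$ contains any given $B_\delta$ for large $j$. Moreover $T(\Omega_j)\to0$, so $\Sigma_j$ is $C^1$ with $\ip\nu X\geq\frac12$ by Lemma \ref{lemm:reg}. Under the hypotheses of Theorem \ref{theo:main}, we can apply \eqref{eq:JT} with $\Omega'=\Omega_j$ and Proposition \ref{prop:mass} with $\lambda=1$. This gives
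\[
J(\Omega_j)=T(\Omega_j)+\cE(\Omega_j)\geq c\,\Theta>0,
\]
where $\Theta>0$ because $N_j$ is non-empty and invariant under the forward flow of $X$. This contradicts $J(\Omega_j)=0$.
\end{proof}

\section{Behavior of large isoperimetric regions}\label{sec:large}

From now on we assume the hypotheses of Theorem \ref{theo:main}. Let $\Omega_j$ be almost isoperimetric regions with $|\Omega_j|_g=|B_{R_j}|_b$ and $R_j\to\infty$. Compare $\Omega_j$ with the centered ball of the same $g$-volume. By \eqref{eq:DgDb} and the last assertion of Proposition \ref{prop:mass},
\begin{equation}\label{eq:upper}
D_g(\Omega_j)\leq Ce^{-R_j}.
\end{equation}

\begin{prop}\label{prop:exhaust}
For every $\delta$, we have $B_\delta\subset\Omega_j$ when $j$ is large.
\end{prop}
\begin{proof}
Let $\Omega$ be a subsequential limit. It is an outer-minimizing $\Lambda$-minimizer. By the density bound, it suffices to show that $\Omega=M$.

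By \eqref{eq:tail} and \eqref{eq:upper}, the sets $\Omega_j\cup B_{r_0}\subset\HH^n$ have bounded deficit $D_b$. Let $\xi_j$ be the centers given by Proposition \ref{prop:quant}, and pass to a finite or ideal limit $\xi$. The perimeter measures converge, so by Reshetnyak's continuity theorem $|\nu^\top|^2$ is integrable over $\Sigma$ outside a compact set. Thus Lemma \ref{lemm:shape} applies. In cases (a) and (b) we replace $\xi$ by an arbitrary ideal point.

We claim that there are sets $\Omega'\subset\HH^n$ that agree with $\Omega$ outside a bounded set and have arbitrarily small tilt. In cases (a) and (b) take $\emptyset$ and $\HH^n$. In case (c), let $w$ be as in \eqref{eq:w}, and let $\bar w$ be its average over $\{L<|x|<2L\}$. Take the region above the graph corresponding to
\[
w'=\bar w+\big(1-\chi(|x|/L-1)\big)(w-\bar w).
\]
By the Poincar\'e inequality on the annulus, $T(\Omega')\leq C\int_{|x|>L}|\nabla w|^2$. This tends to zero as $L\to\infty$, proving the claim.

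Fix such an $\Omega'$. For almost every large $\rho$, the traces of $\Omega_j$ on $\partial B_\rho$ converge in $L^1$ to that of $\Omega$ along a subsequence. Let $\Omega_j'=(\Omega'\cap B_\rho)\cup(\Omega_j\setminus B_\rho)\subset\HH^n$. Up to errors $O(e^{(m-\tau)\rho})+o(1)$ as $j\to\infty$, \eqref{eq:tail} and lower semicontinuity give
\begin{align*}
P_b(\Omega_j')&\leq P_g(\Omega_j)-P_g(\Omega;B_\rho)+P_b(\Omega';B_\rho),\\
|\Omega_j'|_b&=|\Omega_j|_g-V(M,g)+|N\cap B_\rho|_g-|N'\cap B_\rho|_b .
\end{align*}
Insert these into $P_b(\Omega_j')\geq A_b(|\Omega_j'|_b)$, and use $A_b'\to m$ and \eqref{eq:upper}. Letting $j\to\infty$ and then $\rho\to\infty$, we see from \eqref{eq:JT} that $J(\Omega)\leq T(\Omega')$. Hence $J(\Omega)\leq0$, and $\Omega=M$ by Proposition \ref{prop:J}.
\end{proof}

\begin{prop}\label{prop:round}
There is a bounded sequence $\xi_j\in\HH^n$ so that, for large $j$, $\Sigma_j$ is a $C^1$ radial graph about $\xi_j$, and
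\[
d(\xi_j,\cdot)-R_j\to0,\qquad\ip\nu X\to1\qquad\text{uniformly on }\Sigma_j .
\]
\end{prop}
\begin{proof}
We drop the index and regard $\Omega$ as a subset of $\HH^n$. By Proposition \ref{prop:exhaust} and \eqref{eq:tail}, $\cE(\Omega)\to0$. So $D_b(\Omega)\to0$ by \eqref{eq:DgDb} and \eqref{eq:upper}. Let $\xi$ be given by Proposition \ref{prop:quant}. By Lemma \ref{lemm:reg}, $\Sigma$ is $C^1$ and $\ip\nu X\to1$ uniformly. In particular $T(\Omega)\leq C_nD_b(\Omega)$.

Each ray from $\xi$ crosses $\Sigma$ exactly once, so $\Sigma=\{d(\xi,\cdot)=f(x)\}$ for a function $f$ on $\SS^m$ with $|\nabla f|=o(\sinh f)$. Thus $\osc\log\tanh(f/2)\to0$. Since $\max f\to\infty$, also $\min f\to\infty$. We may now apply Proposition \ref{prop:mass} with $\lambda=1/(2C_n)$. With \eqref{eq:DgDb} and \eqref{eq:upper}, it gives
\begin{equation}\label{eq:small}
\tfrac12D_b(\Omega)+c\,\Theta\leq Ce^{-R}.
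\end{equation}

Let $u=e^{-f}$ and $\bar u=\max u$. Since $|\Omega|_b=|B_R|_b+O(1)$, the function $f$ takes the value $R+o(1)$. Hence $\bar u\geq\frac12e^{-R}$. Put $p=m+\frac12$. By Morrey's inequality, \eqref{eq:graph} and \eqref{eq:small},
\[
(\osc u)^p\leq C\int|\nabla u|^p\leq C\int|\nabla u|^2\leq C\bar u^me^{-R}\leq C\bar u^pe^{-R/2}.
\]
Therefore $\osc u=o(\bar u)$, so $f=R+o(1)$ uniformly.

Finally, $S_s\subset N$ for $s\geq R+1-|\xi|$. This gives $\Theta\geq c'\min\{e^{-s_0},e^{|\xi|-R}\}$ for some $c'>0$. By \eqref{eq:small}, $|\xi|$ is bounded.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

Proposition \ref{prop:round} applies to every sequence of almost isoperimetric regions with diverging volume. So there is $C$ such that any almost isoperimetric region of large volume $|B_R|_b$ lies in $B_{R+C}$. For fixed large $V$, the regions in Lemma \ref{lemm:profile} are eventually almost isoperimetric, and hence lie in a fixed compact set. A subsequence converges to an isoperimetric region of volume $V$. This proves existence.

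For uniqueness, we describe surfaces as graphs $\{r=R+v(\theta)\}$ about $o$. Let $v_{\xi,R}$ be the function describing $\partial B_R(\xi)$, and fix $q>m$. The following result is proven in Appendix \ref{app:cmc}.

\begin{prop}\label{prop:cmc}
For large $R$ there is a $C^1$ family $v_R\in W^{2,q}(\SS^m)$ whose graphs $\Sigma^R$ have $H_g=m\coth R$, and $v_R,\partial_Rv_R\to0$ uniformly. Given $C_0$, there is $\epsilon_0>0$ so that the following holds for large $R$. If the graph of $v$ has $H_g=m\coth R$, and $\|v-v_{\xi,R}\|_{W^{2,q}}\leq\epsilon_0$ for some $|\xi|\leq C_0$, then $v=v_R$.
\end{prop}

Since $\partial_R(R+v_R)>0$, the spheres $\Sigma^R$ foliate the complement of a compact set, and the volume they enclose is strictly increasing. It remains to show that every large isoperimetric region is bounded by one of them.

Let $\Omega_j$ be isoperimetric regions with diverging volume, and let $\xi_j$ be as in Proposition \ref{prop:round}. Being $C^1$, the surface $\Sigma_j$ is smooth, with constant mean curvature $H_j$. It is touched from the inside and from the outside by spheres about $\xi_j$ of radius $R_j+o(1)$. As $\tau>2$, the maximum principle gives $H_j=m\coth(R_j+o(1))$. We change $R_j$ by $o(1)$ so that $H_j=m\coth R_j$.

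Because $\xi_j$ is bounded, $\Sigma_j$ is the graph of a function $v_j$ with $|\nabla v_j|=o(e^{R_j})$, and $w_j=v_j-v_{\xi_j,R_j}$ tends to zero uniformly. By formula \eqref{eq:H} below and the decay of $h$,
\[
|\Delta w_j|\leq o(1)|\nabla^2w_j|+C(1+|\nabla w_j|^2)\qquad\text{on }\SS^m .
\]
The $L^q$ estimate for $\Delta$ and the inequality $\|\nabla w\|_{L^{2q}}^2\leq C\|w\|_{L^\infty}\|w\|_{W^{2,q}}$ bound $w_j$ in $W^{2,q}$. Hence $w_j\to0$ in $C^1$. Subtracting the equations for $v_j$ and $v_{\xi_j,R_j}$ now shows that $\Delta w_j\to0$ in $L^q$, so $w_j\to0$ in $W^{2,q}$. By Proposition \ref{prop:cmc}, $\Sigma_j=\Sigma^{R_j}$ for large $j$. This completes the proof of Theorem \ref{theo:main}. The expansion \eqref{eq:profile} is derived at the end of Appendix \ref{app:cmc}.\qed

\appendix

\section{Large spheres of constant mean curvature}\label{app:cmc}

Here we prove Proposition \ref{prop:cmc}. The point $\xi$ ranges over a fixed ball, and we use the coordinates $\vec\xi=\theta(\xi)\sinh|\xi|\in\RR^n$. All estimates in $C^k$ refer to the variables $(\xi,R)$. Put $\epsilon=e^{(2-\tau)R}$. The condition $2\tau>n+2$ says that $\epsilon^2=o(e^{(1-m)R})$.

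\subsection{Coordinate spheres}
Let $N=\HH^n\setminus B_R(\xi)$, and define
\[
G(\xi,R)=\int_{\partial N}(dA_g-dA_b)+m\coth R\int_N(dV_g-dV_b).
\]
With $k$ as in \S\ref{sec:mass}, we have $2G=\int_{\partial N}k+m\coth R\int_N\tr h$ up to a quadratic remainder. Writing $\partial N$ as a radial graph about $o$, one sees that this remainder is $O(e^{(m-2\tau)R})$ in $C^2$. For $W=\cosh d(\xi,\cdot)$,
\[
\Div\UU(W-\cosh R)=(W-\cosh R)\cL h+m\cosh R\,\tr h .
\]
Integrate this over $N$. The constant contributes no flux at infinity, since $\tau>m$. We obtain
\[
\sinh R\Big(\int_{\partial N}k+m\coth R\int_N\tr h\Big)=\mu\cosh|\xi|-\int_N(W-\cosh R)\cL h .
\]
The last integrand vanishes on $\partial N$. So two differentiations produce only integrals over $N$ and $\partial N$ of $O(e^r)\,\cL h$, and these are $O(e^{(n-\tau')R})$. Therefore
\begin{equation}\label{eq:G}
e^RG(\xi,R)=\mu\cosh|\xi|+o(1)\qquad\text{in }C^2 .
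\end{equation}

\subsection{The reduction}
Let $\varpi=|\nabla v|^2/\sinh^2r$. The graph $r=R+v$ has hyperbolic mean curvature
\begin{equation}\label{eq:H}
H_b=\frac1{\sqrt{1+\varpi}}\Big[\Big(m+\frac\varpi{1+\varpi}\Big)\coth r-\frac{\Delta v}{\sinh^2r}+\frac{\nabla^2v(\nabla v,\nabla v)}{(1+\varpi)\sinh^4r}\Big],
\end{equation}
where the derivatives are taken on $\SS^m$. On bounded subsets of $W^{2,q}$ consider the $L^q$-valued maps
\[
\cH(R,v)=e^{2R}(H_b-m\coth R),\qquad\cK(R,v)=e^{2R}(H_g-H_b).
\]
We wish to solve $\cH+\cK=0$. Both $\cH$ and $v_{\xi,R}$ depend smoothly on $e^{-2R}$, up to and including $e^{-2R}=0$, and $\cH(R,v_{\xi,R})=0$. The mean curvature involves one derivative of the metric. So Definition \ref{defi:AH} gives $\cK=\cK_1+\cK_2$, where $\cK_1$ and its first two derivatives in $(R,v)$ are $O(\epsilon)$, while $\cK_2$ and its first derivatives are $O(e^{(2-\tau')R})=o(e^{(1-m)R})$.

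Let $Z_i=\theta_i\partial_r+\coth r\,\nabla^{\SS^m}\theta_i$, $i=1,\dots,n$, be the Killing fields of $b$ that translate through $o$. On the graph write $\ip{Z_i}\nu\,dA=e^{mR}z_i\,d\theta$, so that
\[
z_i(R,v)=e^{-mR}\sinh^mr\,\big(\theta_i-\coth r\,\ip{\nabla\theta_i}{\nabla v}\big).
\]
Isometries preserve area and volume, so $\int\cH(R,v)z_i(R,v)\,d\theta=0$ for every $v$.

The linearization of $\cH$ at $v_{\xi,R}$ is the Jacobi operator of a round sphere. Up to a diffeomorphism and positive factors, which depend smoothly on $(\xi,e^{-2R})$, it is $-(\Delta+m)$. Its kernel is spanned by the $\xi$-derivatives of $v_{\xi,R}$, and its range is the annihilator of the $z_i(R,v_{\xi,R})$. By the implicit function theorem there is, in a ball of fixed small radius, a unique $w(\xi,R)$ that is $L^2$-orthogonal to the kernel and satisfies
\[
(\cH+\cK)(R,v_{\xi,R}+w)\in\operatorname{span}\{z_i(R,v_{\xi,R})\}.
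\]
Moreover $w=O(\epsilon)$ in $C^1$, with values in $W^{2,q}$. Any $v$ close to the family $\{v_{\xi,R}\}$ can be written as $v_{\xi,R}+w$ with $w$ small and orthogonal to the kernel. Testing against $z_i(R,v)$, we see that the solutions of $\cH+\cK=0$ near the family correspond exactly to the zeros of
\[
\xi\mapsto\Psi\big(R,v_{\xi,R}+w(\xi,R)\big),\qquad\Psi_i(R,v)=\int\cK(R,v)\,z_i(R,v)\,d\theta .
\]
By the bounds on $\cK_1$, $\cK_2$ and $w$, dropping $w$ changes this map by $O(\epsilon^2)+o(e^{(1-m)R})$ in $C^1$. Next, the first variation formula gives
\[
Z_iG=\int_{\partial B_R(\xi)}(H_g-H_b)\ip{Z_i}\nu\frac{dV_g}{dV_b}\,dA ,
\]
where $Z_i$ acts on the variable $\xi$. Hence $\Psi_i(R,v_{\xi,R})=e^{(2-m)R}Z_iG+O(e^{(2-2\tau)R})$ in $C^1$. Since $Z_i\cosh|\xi|=\vec\xi_i$, we conclude from \eqref{eq:G} that
\[
e^{(m-1)R}\,\Psi\big(R,v_{\xi,R}+w(\xi,R)\big)=\mu\,\vec\xi+o(1)\qquad\text{in }C^1 .
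\]
For large $R$ this map has exactly one zero $\xi(R)$ in the fixed ball, and both $\vec\xi(R)$ and $\vec\xi\,'(R)$ tend to zero. Proposition \ref{prop:cmc} follows, with $v_R=v_{\xi(R),R}+w(\xi(R),R)$.\qed

\subsection{The isoperimetric profile}
The functional $P_g-m\coth R\,|\cdot|_g$ is critical at $v_R$, and its second derivative in $v$ is $O(e^{(m-2)R})$. Its values at $v_R$ and $v_{\xi(R),R}$ therefore differ by $O(e^{(m-2)R}\epsilon^2)=o(e^{-R})$. If $\Sigma^R$ encloses volume $V$, this says that
\[
A_g(V)=P_b(B_R)+m\coth R\,\big(V-V(M,g)-|B_R|_b\big)+G(\xi(R),R)+o(e^{-R}).
\]
The term in parentheses is $O(e^{mR}\epsilon)$, and $A_b''=O(e^{-(m+2)R})$. So the first two terms add up to $A_b(V-V(M,g))+o(e^{-R})$. Now \eqref{eq:G} gives \eqref{eq:profile}.

\section{Proof of Proposition \ref{prop:bubble}}\label{app:bubble}

We use the following case of the positive mass theorem.

\begin{theo}[S.\ Brendle and Y.\ Wang {\cite[Theorem 1.5]{BW}}]\label{theo:BW}
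Let $(\hat\Sigma,\hat g)$ be a complete connected manifold of dimension $m\geq3$, with an end $E$ diffeomorphic to the exterior of a ball in $\RR^m$. If $m=3$, assume that $\hat\Sigma\setminus E$ is bounded. Let $\varrho,Q$ be smooth positive functions, with $\varrho=1$ near infinity in $E$. Suppose that for some $\delta_0>0$ and all $k$,
\[
\partial^k(\hat g_{ij}-\delta_{ij})=O(|x|^{2-m-k-\delta_0}),\qquad\partial^kQ=O(|x|^{-m-k-\delta_0})\qquad\text{on }E .
\]
Then the inequality
\[
\int\varrho|df|^2+\frac12\int\varrho\Big(R_{\hat g}-2\Delta\log\varrho-\frac{m+1}{m+2}|d\log\varrho|^2\Big)f^2\geq\int\varrho\,Qf^2
\]
fails for some smooth $f$ that is constant near infinity in $E$ and has bounded support outside $E$.
\end{theo}

Indeed, otherwise $(\hat\Sigma,\hat g,\varrho,Q)$ would be a dataset of mass zero in the sense of \cite{BW}. For $n\leq7$ we need only the case $m\leq6$, $\varrho\equiv1$ and $\hat\Sigma\setminus E$ bounded, which is part of the classical argument of Schoen and Yau \cite[\S4]{Sc}.

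Suppose now that $\Omega$ minimizes $F$, that $F(\Omega)<0$, and that $\Sigma$ misses the support of $\varphi$. The ambient metric is $g_\rho$ throughout.

\subsection{Shape of the minimizer}
Bounded perturbations change $F$ as they change $P-\int_\Omega(m+\eta-\varphi)$. So $\Omega$ is an outer-minimizing $\Lambda$-minimizer, and Lemma \ref{lemm:shape} applies.

Choose $t_1$ so that $\{t\geq t_1\}$ misses $B_{\rho+1}$. For almost every such $t_1$, adding $\{t>t_1\}$ to $\Omega$ creates only boundary with $\nu=Y$. This lowers $F$ by at least $\int_{N\cap\{t>t_1\}}\eta$. Hence $\{t>t_1\}\subset\Omega$, which excludes case (a). In case (b), \eqref{eq:Nbdd} would give $F(\Omega)=P(\Omega)+\int_N(m+\eta-\varphi)\geq0$. So (c) holds, with $u\leq t_1$.

The parallel hypersurfaces in a thin collar of $\partial M$ have mean curvature less than $m+\eta$. By the divergence theorem, adding the collar to $\Omega$ would lower $F$ unless it is already contained in $\Omega$. Thus $\Sigma$ is disjoint from $\partial M$. It is smooth, with $H=m+\eta$, outside a compact set $S$ of Hausdorff dimension at most $m-7$, which is empty if $n\leq7$ \cite{Ma,Mo}. Let $\hat\Sigma$ be the component of $\Sigma\setminus S$ that contains the end. There $u$ satisfies
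\begin{equation}\label{eq:pde}
u\,\Div\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=m\Big(1-\frac1{\sqrt{1+|\nabla u|^2}}\Big)+\eta .
\end{equation}
The second variation formula, the Gauss equation and \eqref{eq:eta} give
\begin{equation}\label{eq:stab}
\int_{\hat\Sigma}\Big(|\nabla f|^2+\frac12R_\Sigma f^2\Big)\geq2c_0\int_{\hat\Sigma}\eta f^2
\end{equation}
for all $f\in C^\infty_c(\hat\Sigma)$.

\subsection{The case $n=3$}
Interior estimates for \eqref{eq:pde} give $|\nabla^2u|\leq C/u$. On the end, the induced metric is $u^{-2}(dx^2+du^2)$. Let $\omega$ be the connection form of the orthonormalized coordinate frame. In Euclidean norms,
\[
|\omega|\leq C\big(|\nabla u|/u+|\nabla u||\nabla^2u|\big)\leq C|\nabla u|/u\in L^2(dx).
\]
Let $f_i(|x|)$ be logarithmic cutoffs, equal to $1$ on larger and larger compact sets, with $\int|\nabla f_i|^2dx\to0$. The induced metric is uniformly quasiconformal to $dx^2$, so their Dirichlet energies on $\hat\Sigma$ also tend to zero. By the Gauss--Bonnet formula,
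\[
\frac12\int R_\Sigma f_i^2=2\pi(e-1)+O\Big(\int|\nabla f_i||\omega|\,dx\Big)\leq o(1),
\]
where $e\leq1$ is the Euler characteristic of $\hat\Sigma$. This contradicts \eqref{eq:stab}.

\subsection{Asymptotics and strong stability for $n\geq4$}
Let $w=u^{1-m/2}\geq t_1^{1-m/2}$. Since $\nabla w\in L^2$ on the end, there is a constant $w_\infty>0$ with $w-w_\infty\in L^{2m/(m-2)}$. As $u$ is Lipschitz, it follows that $u$ converges uniformly to a constant $u_\infty>0$.

Thus \eqref{eq:pde} is uniformly elliptic, with coefficients tending to those of the Laplacian. Its right side is $O(|\nabla u|^2)+O(|x|^{-2\tau})$. Apply the local maximum estimate to $e^{\pm C(u-u_\infty)}-1$ on the annuli $\{\lambda<|x|<4\lambda\}$. This gives $u-u_\infty=O(|x|^{1-m/2})$. The scale-invariant $W^{2,q}$ estimate (absorbing the quadratic term as in \S\ref{sec:proof}) and the Schauder estimates then give $\partial^k(u-u_\infty)=O(|x|^{1-m/2-k})$ for all $k$. In terms of $w$, equation \eqref{eq:pde} reads
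\[
\Delta w=O\big(|\nabla u|^2|\nabla^2u|+|\nabla u|^4+\eta\big)=O(|x|^{-m-2}),
\]
with the corresponding bounds on derivatives. Hence, for some constant $\alpha$,
\[
w=w_\infty+\alpha|x|^{2-m}+O(|x|^{3/2-m}),
\]
and this expansion may be differentiated.

Let $f$ be a smooth function on $\hat\Sigma$ that vanishes near $S$ and is constant near infinity. Deform $\Omega$ with normal speed $f$, using on the end the graphs of $u+s\psi$, where $\psi=-fu\sqrt{1+|\nabla u|^2}$. These are admissible competitors, because $\Omega$ minimizes $F$ among all regions. For large $\lambda$, the contribution of $\{|x|>\lambda\}$ to $F$ is
\[
\int_{|x|>\lambda}\Big(u^{-m}\big(\sqrt{1+|\nabla u|^2}-1\big)+\int_0^u\eta\,t^{-n}\,dt\Big)dx .
\]
Its first two derivatives in $s$ are given by absolutely convergent integrals. The first variation of $F$ reduces to a boundary term at infinity, which is a non-zero multiple of $\alpha f(\infty)$. Hence $\alpha=0$.

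The second variation over $\{|x|\leq\lambda\}$ is the usual expression plus an integral over $\{|x|=\lambda\}$, each term of which contains a factor $\nabla u$. This integral is $O(\lambda^{m-1}\cdot\lambda^{1/2-m})$ and tends to zero. Thus \eqref{eq:stab} holds for all such $f$.

Since $\alpha=0$, the induced metric $g_\Sigma$ has the decay required in Theorem \ref{theo:BW}, after $x$ is rescaled. So does $\eta$. If $S=\emptyset$, we obtain a contradiction by taking $\varrho=1$ and $Q=c_0\eta$.

\subsection{The singular set}
If $S\neq\emptyset$, then $m\geq7$. We send $S$ to infinity by the conformal change used in \cite{BW}, which develops that of \cite{BHHSZ}. Put
\[
\kappa=\frac{2(m-2)}{m+2}<2,\qquad p=m-\frac52 .
\]
For $y\in S$ let $d_y$ be the ambient distance to $y$. The mean curvature of $\Sigma$ is bounded, so for small $d_y$,
\[
\Delta_\Sigma d_y^{-p}=p\,d_y^{-p-2}\big((p+2)|\nabla^\Sigma d_y|^2-m+O(d_y)\big)\leq0 .
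\]
Cutting $d_y^{-p}$ off at a fixed small radius gives functions $G_y\geq0$. They are supported in a fixed compact set, and $\Delta_\Sigma G_y\leq C$ uniformly in $y$.

Since $p-\kappa>m-7$, for each $i\geq1$ we can cover $S$ by finitely many balls, with centers $y_{ij}\in S$ and radii $s_{ij}$, so that $\sum_js_{ij}^{p-\kappa}\leq2^{-i}$. Define
\[
\phi=1+\epsilon\sum_{i,j}s_{ij}^{p-\kappa}G_{y_{ij}},\qquad\hat g=\phi^{2/\kappa}g_\Sigma,\qquad\varrho=\phi^{-(m-2)/\kappa}.
\]
The function $\phi$ is smooth on $\hat\Sigma$ and equals $1$ near infinity. For small $\epsilon>0$, it satisfies $\Delta_\Sigma\phi\leq\kappa c_0\eta\phi$.

For large $i$, a curve crossing an annulus $\{s_{ij}<d_{y_{ij}}<2s_{ij}\}$ has $\hat g$-length at least $(2^{-p}\epsilon)^{1/\kappa}$. Every tail of a curve converging to a point of $S$ crosses such an annulus. Hence $\hat g$ is complete.

The conformal transformation laws give $\varrho|df|_{\hat g}^2\,dV_{\hat g}=|\nabla f|^2dV_{g_\Sigma}$ and
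\[
\varrho\Big(R_{\hat g}-2\Delta_{\hat g}\log\varrho-\frac{m+1}{m+2}|d\log\varrho|_{\hat g}^2\Big)dV_{\hat g}=\Big(R_\Sigma-\frac2\kappa\,\frac{\Delta_\Sigma\phi}\phi\Big)dV_{g_\Sigma}.
\]
By \eqref{eq:stab}, the inequality in Theorem \ref{theo:BW} therefore holds for all test functions, with $Q=c_0\eta\,\phi^{-2/\kappa}$. This contradiction proves Proposition \ref{prop:bubble}.\qed

\end{document}
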